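\documentclass[oneside,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setenumerate[0]{label={\rm (\roman*)}, leftmargin=*}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\one}{\mathbf{1}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Inf}{Inf}

\begin{document}
\title{Influences in Quasi-Clifford Algebras, and the Quantum KKL Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma=(\cV,\cE)$ be a finite graph. Its quasi-Clifford algebra $\fC(\Gamma)$ is generated by the vertices, which square to $\one$, anticommute when adjacent and commute otherwise. A self-adjoint element with square $\one$ is called Boolean. For a graph without edges these elements are the Boolean functions on a cube. For a perfect matching they are the quantum Boolean functions of Montanaro and Osborne.

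We show that every Boolean element of trace $0$ has a vertex of influence at least
$$\frac{2+\log m}{258\,|\cV|},\qquad\textrm{where } m=\frac{|\cV|^2}{|\cV|+2|\cE|},$$
and that this is optimal up to the constant. In particular, a balanced quantum Boolean function on $n$ qubits has a qubit of influence at least $(\log n)/(516n)$. This proves the quantum Kahn--Kalai--Linial conjecture. The proof views $\fC(\Gamma)$ as a twisted group algebra of a vector space over $\mathbb{F}_2$ and compares its Jordan product with its Lie bracket.

We extend the result to sites of any dimension, and show that the two classical refinements of the Kahn--Kalai--Linial theorem, due to Talagrand and to Friedgut, both fail for qubits.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, graphs are finite and simple, algebras are complex, and $\log$ is the natural logarithm. We study how much a self-adjoint involution in an algebra defined by a graph must depend on a single generator.

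Let $\Gamma=(\cV,\cE)$ be a graph with at least one vertex, and write $v\sim w$ if $\{v,w\}\in\cE$. The \emph{quasi-Clifford algebra} $\fC(\Gamma)$ of Gastineau-Hills \cite{GH} has generators $v\in\cV$ and relations
$$\begin{array}{lll}
v^2&=\one,&\\
vw&=-wv&\textrm{if } v\sim w,\\
vw&=wv&\textrm{if } v\not\sim w.
\end{array}$$
It carries an adjoint fixing the generators and a normalized trace $\tr$, and hence norms $\|X\|_p=(\tr|X|^p)^{1/p}$; see Section \ref{sect:algebra}. An element $A$ is \emph{Boolean} if $A^*=A$ and $A^2=\one$. Its \emph{variance} is $\Var(A)=1-\tr(A)^2$.

For $v\in\cV$ let $\tau_v$ be the automorphism that negates $v$ and fixes the other generators. The \emph{derivative} of $A$ at $v$, the \emph{influence} of $v$ and the \emph{total influence} are
$$\partial_vA=\tfrac12(A-\tau_v(A)),\qquad I_v(A)=\|\partial_vA\|_2^2,\qquad I(A)=\sum_{v\in\cV}I_v(A).$$

If $\Gamma$ has $n$ vertices and no edges, then Boolean elements are functions from $\{\pm1\}^n$ to $\{\pm1\}$. The theorem of Kahn, Kalai and Linial \cite{KKL} then provides a vertex of influence at least $c\Var(A)(\log n)/n$, with $c>0$ absolute. If $\Gamma$ is complete, then $\fC(\Gamma)$ is a Clifford algebra and the logarithm is lost, since $n^{-1/2}\sum_v v$ is Boolean and all its influences equal $1/n$. This failure is known; see \cite{JLLZ,JLZ}.

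Our first result covers all graphs. The edges enter through the quantity
$$M(A)=\sum_{v\in\cV}I_v(A)^2+2\sum_{\{v,w\}\in\cE}I_v(A)I_w(A).$$

\begin{theorem}\label{main}
Let $A\neq\pm\one$ be a Boolean element of $\fC(\Gamma)$. Then
$$I(A)\ \geq\ \frac{1}{256}\Var(A)\,\log\frac{I(A)}{M(A)}.$$
\end{theorem}

The proof occupies Sections \ref{sect:algebra} to \ref{sect:influences}. It yields the following bound in terms of the number of edges.

\begin{theorem}\label{edges}
Put $m=|\cV|^2/(|\cV|+2|\cE|)$. Then every Boolean element $A$ of $\fC(\Gamma)$ satisfies
$$\max_{v\in\cV}I_v(A)\ \geq\ \frac{2+\log m}{258\,|\cV|}\Var(A).$$
If $\Gamma$ is a disjoint union of $m$ complete graphs of equal size, then some Boolean element has variance at least $3/4$ and all influences at most $6(2+\log m)/|\cV|$.
\end{theorem}

The case of most interest is a perfect matching with $n$ edges, for which $\fC(\Gamma)$ is the algebra $M(2,\mathbb{C})^{\otimes n}$ of $n$ qubits. More generally, for $A\in M(q,\mathbb{C})^{\otimes n}$ put
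$$\Inf_j(A)=\|A-E_jA\|_2^2,$$
where $E_j$ applies $W\mapsto\tr(W)\one$ to the $j$-th factor, and traces are again normalized. Montanaro and Osborne \cite{MO} conjectured that for $q=2$ every Boolean $A$ of trace $0$ has $\Inf_j(A)\geq c(\log n)/n$ for some $j$. This is known as the quantum KKL conjecture. We prove it in Section \ref{sect:matrix}, for every $q$.

\begin{theorem}\label{qkkl}
Let $q\geq2$ and let $A\in M(q,\mathbb{C})^{\otimes n}$ be Boolean.
\begin{enumerate}
\item If $q=2$, then $\displaystyle\max_j\Inf_j(A)\geq\frac{\log n}{516\,n}\Var(A)$.
\item In general, $\displaystyle\max_j\Inf_j(A)\geq\frac{\log n}{4096\,\lceil\log_2q\rceil\,n}\Var(A)$.
\end{enumerate}
\end{theorem}

In \cite{MO} one finds the bound $\Var(A)/n$ and a proof of the conjecture in special cases. Rouz\'e, Wirth and Zhang \cite{RWZ} proved analogues of the classical theorems for the $L^1$-influences $\|A-E_jA\|_1$. Their results were sharpened, and extended to $L^p$-influences with $p<2$, by Blecher, Gao and Xu \cite{BGX} and by Jiao, Lin, Luo and Zhou \cite{JLLZ}; for Clifford algebras see \cite{JLZ}. These influences can be much larger than $\Inf_j(A)$, and the case $p=2$ is left open in those papers. We know of no earlier proof of it.

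The difficulty is the following. The derivatives of a classical Boolean function take values in $\{0,\pm1\}$. A small derivative therefore has small support, and hypercontractivity pushes it to high degree. A quantum derivative can be small everywhere and have low degree, as in Example \ref{ex:junta}.

To get around this we use the description of $\fC(\Gamma)$ given by Cuypers \cite{Cuypers}. There the algebra is a twisted group algebra of an $\mathbb{F}_2$-space, and an alternating form $f$ decides whether the product of two basis elements is their Lie bracket or their Jordan product. We estimate both products. The Jordan product of $A$ and $\partial_vA$ is $(\partial_vA)^2$, so a small derivative almost anticommutes with $A$. The form $f$ shows that the low degree part of $\partial_vA$ almost commutes with $A$, on average over $v$, when $M(A)/I(A)$ is small. Together these facts force the low degree part to be small.

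Talagrand \cite{Talagrand} strengthened the classical theorem to the inequality $\Var(A)\leq C\sum_j\Inf_j(A)/\log(e/\Inf_j(A))$. Friedgut \cite{Friedgut} showed that a Boolean function of bounded total influence is close to a function of boundedly many variables. Neither statement survives for qubits.

\begin{theorem}\label{negative}
\begin{enumerate}
\item For every $\varepsilon>0$ there are $n$ and a Boolean $A\in M(2,\mathbb{C})^{\otimes n}$ with $\Var(A)=1$ and
$$\sum_j\frac{\Inf_j(A)}{\log(e/\Inf_j(A))}<\varepsilon.$$
\item For every $N\geq1$ there is a Boolean $A\in M(2,\mathbb{C})^{\otimes(N+1)}$ with $\sum_j\Inf_j(A)\leq2$, such that $\|A-B\|_2^2>1/3$ for all $B$ acting on at most $N/2$ qubits.
\end{enumerate}
\end{theorem}

The examples proving this are in Section \ref{sect:examples}.

\section{The algebra of a graph and its alternating form}\label{sect:algebra}

Let $V$ be the $\mathbb{F}_2$-space of subsets of $\cV$, with symmetric difference as addition. We write $|x|$ for the size of $x\in V$. Fix a linear order on $\cV$, and let $\gamma_x\in\fC:=\fC(\Gamma)$ be the product of the vertices of $x$ in increasing order. Let $g(x,y)$ be the parity of the number of pairs $(v,w)\in x\times y$ with $v\sim w$ and $v>w$. This is a bilinear form on $V$.

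By \cite[Theorem 1.1]{Cuypers}, which extends a result on Clifford algebras from \cite{AM}, the elements $\gamma_x$ form a basis of $\fC$ and
\begin{equation}\label{twisted}
\gamma_x\gamma_y=(-1)^{g(x,y)}\gamma_{x+y}.
\end{equation}
The bilinear form $f(x,y)=g(x,y)+g(y,x)$ is alternating. It is the parity of the number of adjacent pairs in $x\times y$. We write $x\sim y$ if there is at least one such pair, so $f(x,y)=1$ implies $x\sim y$.

We normalize the Lie bracket and the Jordan product as
$$[X,Y]=\tfrac12(XY-YX),\qquad X\circ Y=\tfrac12(XY+YX).$$
Then $XY=X\circ Y+[X,Y]$, and
\begin{equation}\label{bracket}
[\gamma_x,\gamma_y]=\begin{cases}\pm\gamma_{x+y}&\textrm{if } f(x,y)=1,\\ 0&\textrm{if } f(x,y)=0.\end{cases}
\end{equation}

By \eqref{twisted}, left multiplication by $\gamma_x$ is a signed permutation matrix, whose diagonal vanishes if $x\neq0$. So we may regard $\fC$ as an algebra of matrices closed under adjoints, with $\gamma_x^*=\gamma_x^{-1}=\pm\gamma_x$. Let $\tr$ be the matrix trace, scaled so that $\tr(\one)=1$. The basis $(\gamma_x)$ is orthonormal for the inner product $\tr(X^*Y)$. The norms $\|\cdot\|_p$ satisfy H\"older's inequality and are unchanged by multiplication with unitaries. The operator norm is denoted by $\|\cdot\|_\infty$.

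We write $X=\sum_x\hat X(x)\gamma_x$. For real $d$, we say that $X$ has \emph{degree at most $d$} if $\hat X(x)=0$ whenever $|x|>d$. For $\xi\in\{\pm1\}^{\cV}$ put $\xi^x=\prod_{v\in x}\xi_v$.

The next lemma is a special case of Biane's hypercontractive inequality \cite{Biane}. It also follows at once from the commutative case.

\begin{lemma}\label{bonami}
If $Y\in\fC$ has degree at most $d$, then $\|Y\|_4\leq3^{d/2}\|Y\|_2$.
\end{lemma}

\begin{proof}
Let $b(\xi)=\sum_x|\hat Y(x)|\xi^x$, with $\xi$ uniformly distributed. By \eqref{twisted},
$$\|Y\|_4^4=\tr(Y^*YY^*Y)\leq\sum_{x_1+x_2+x_3+x_4=0}\ \prod_{i=1}^4|\hat Y(x_i)|=\EE\,b^4.$$
Bonami's inequality \cite{Bonami}, \cite[Section 9.1]{OD} states that a real multilinear polynomial $b$ of degree at most $d$ satisfies $\EE\,b^4\leq9^d(\EE\,b^2)^2$. Here $\EE\,b^2=\|Y\|_2^2$.
\end{proof}

\section{Involutions and derivatives}\label{sect:involutions}

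For $\xi\in\{\pm1\}^{\cV}$ define $\tau_\xi(\gamma_x)=\xi^x\gamma_x$. By \eqref{twisted} this is an automorphism of $\fC$. It preserves adjoints and the trace, and hence all our norms. These are the identity and the involutions attached in \cite{Cuypers} to the hyperplanes of $V$, and $\tau_v$ is one of them.

The map $\partial_v$ is the orthogonal projection onto the span of the $\gamma_x$ with $v\in x$. So for Boolean $A$ we have
\begin{equation}\label{fourier}
I_v(A)=\sum_{x\ni v}|\hat A(x)|^2,\qquad I(A)=\sum_x|x|\,|\hat A(x)|^2,\qquad\Var(A)=\sum_{x\neq0}|\hat A(x)|^2.
\end{equation}
In particular $I(A)\geq\Var(A)$. Moreover, $\partial_vA$ is self-adjoint and $\|\partial_vA\|_\infty\leq1$.

For $t>0$ define the linear map $T_t$ by $T_t\gamma_x=e^{-t|x|}\gamma_x$. It commutes with every $\partial_v$ and preserves self-adjointness.

We need a gradient estimate of a standard kind; compare \cite{BELP,RWZ}. The proof below uses biased signs, as in \cite{IHV}.

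\begin{lemma}\label{gradient}
Let $X,Y\in\fC$ with $\|X\|_\infty\leq1$, let $t>0$, and put $X_v=T_t\partial_vX$. Then
$$\sum_v\|X_vY\|_2^2\leq\frac{\|Y\|_2^2}{2t}\qquad\textrm{and}\qquad\sum_v\|YX_v\|_2^2\leq\frac{\|Y\|_2^2}{2t}.$$
\end{lemma}

\begin{proof}
Let the $\xi_v$ be independent signs with mean $\rho=e^{-t}$. The random variables $\eta_v=(\xi_v-\rho)/\sqrt{1-\rho^2}$ are orthonormal. The expectation of $\eta_v\xi^x$ is $\sqrt{1-\rho^2}\,\rho^{|x|-1}$ if $v\in x$, and $0$ otherwise. Hence
$$\EE\big(\eta_v\,\tau_\xi(X)\big)=\sqrt{e^{2t}-1}\;X_v.$$
Apply Bessel's inequality to the function $\xi\mapsto\tau_\xi(X)Y$, which takes its values in the Hilbert space $\fC$. This gives
$$(e^{2t}-1)\sum_v\|X_vY\|_2^2\leq\EE\,\|\tau_\xi(X)Y\|_2^2\leq\|Y\|_2^2.$$
As $e^{2t}-1\geq2t$, the first inequality follows. For the second, use $Y\tau_\xi(X)$.
\end{proof}

\section{The Lie bracket}\label{sect:lie}

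Operators of low degree and small influences behave like commuting variables. This principle is familiar from quantum invariance principles such as the one in \cite{QY}. In this section we use the form $f$ to give a quantitative version for any graph.

\begin{proposition}\label{lie}
For all $X,Y\in\fC$ and all $\kappa>0$ we have
$$\|[X,Y]\|_2^2\ \leq\ 4\sum_{x\sim y}(1+2\kappa)^{|x|}\,(1+2/\kappa)^{|y|}\,|\hat X(x)|^2\,|\hat Y(y)|^2.$$
\end{proposition}

\begin{proof}
Put $a(x)=|\hat X(x)|$ and $b(y)=|\hat Y(y)|$. A pair $(x,y)$ is determined by the pairwise disjoint sets $r=x\setminus y$, $s=y\setminus x$ and $c=x\cap y$, and then $x+y=r+s$. Since $f$ is alternating,
$$f(x,y)=f(r+c,s+c)=f(r+c,s)+f(r,c).$$
So $f(x,y)=1$ forces $r+c\sim s$ or $r\sim c$. For disjoint $r$ and $s$ define
$$\Sigma_1(r,s)=\sum_{c:\ r+c\sim s}a(r+c)\,b(s+c),\qquad\Sigma_2(r,s)=\sum_{c:\ r\sim c}a(r+c)\,b(s+c),$$
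where $c$ runs over sets disjoint from $r$ and $s$.

By \eqref{bracket}, the coefficient of $\gamma_z$ in $[X,Y]$ has absolute value at most
$$\sum_{s\subseteq z}(\Sigma_1+\Sigma_2)(z\setminus s,s).$$
We apply the Cauchy--Schwarz inequality with weights $\kappa^{|s|}$, whose sum over $s\subseteq z$ is $(1+\kappa)^{|z|}$. Summing over $z$ we find
\begin{equation}\label{firstCS}
\|[X,Y]\|_2^2\leq2\sum_{r\cap s=\emptyset}(1+\kappa)^{|r|}(1+1/\kappa)^{|s|}\big(\Sigma_1(r,s)^2+\Sigma_2(r,s)^2\big).
\end{equation}

Next we apply Cauchy--Schwarz to the sums over $c$, with weights $\kappa^{|c|}$. For $\Sigma_1$ we keep the condition in the first factor, and for $\Sigma_2$ in the second:
\begin{align*}
\Sigma_1(r,s)^2&\leq\Big(\sum_{c:\ r+c\sim s}\kappa^{|c|}a(r+c)^2\Big)\Big(\sum_{c'}\kappa^{-|c'|}b(s+c')^2\Big),\\
\Sigma_2(r,s)^2&\leq\Big(\sum_{c}\kappa^{|c|}a(r+c)^2\Big)\Big(\sum_{c':\ r\sim c'}\kappa^{-|c'|}b(s+c')^2\Big).
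\end{align*}
Here $c$ and $c'$ are disjoint from $r$ and $s$. In each term of either product, the sets $x=r+c$ and $y=s+c'$ satisfy $x\sim y$. The quadruple $(r,c,s,c')$ is determined by $x$, $y$ and the subsets $c\subseteq x$ and $c'\subseteq y$. So the right hand side of \eqref{firstCS} is at most
$$4\sum_{x\sim y}a(x)^2b(y)^2\Big(\sum_{c\subseteq x}(1+\kappa)^{|x|-|c|}\kappa^{|c|}\Big)\Big(\sum_{c'\subseteq y}(1+1/\kappa)^{|y|-|c'|}\kappa^{-|c'|}\Big).$$
The two inner sums equal $(1+2\kappa)^{|x|}$ and $(1+2/\kappa)^{|y|}$.
\end{proof}

From now until the end of the proof of Theorem \ref{main} we fix a Boolean element $A\neq\pm\one$. We write $I_v=I_v(A)$ and $I=I(A)$, and put
$$\beta=\frac{I}{\Var(A)}\geq1,\qquad\delta=\frac{M(A)}{I}.$$
Given real numbers $t>0$ and $D\geq d>0$, let
$$A_v=\partial_vA,\qquad B_v=T_tA_v=B_v'+B_v'',$$
where $B_v'$ collects the terms with $|x|\leq d$ and $B''_v$ the others. Then
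\begin{equation}\label{Bbounds}
\|B_v'\|_2^2\leq\|B_v\|_2^2\leq I_v,\qquad\|B_v''\|_2^2\leq e^{-2td}I_v.
\end{equation}

\begin{lemma}\label{commute}
With this notation,
$$\frac1I\sum_v\|[A,B_v]\|_2^2\ \leq\ \frac1{\sqrt{2tD}}+\frac{e^{-td}}{\sqrt{2t\beta}}+2\sqrt{d\delta}\,\Big(\frac{3e^2D}{d}\Big)^{d/2}.$$
\end{lemma}

\begin{proof}
Write $A=\tr(A)\one+A'+A''$, where $A'$ collects the terms with $0<|x|\leq D$ and $A''$ those with $|x|>D$. By \eqref{fourier},
$$\|A'\|_2^2\leq I/\beta,\qquad\|A''\|_2^2\leq I/D.$$
Put $G_v=[A,B_v]$. Then $G_v^*=-G_v$. Since $A$ is unitary, $\|G_v\|_2\leq\|B_v\|_2$, and so $\sum_v\|G_v\|_2^2\leq I$. We have
$$\sum_v\|G_v\|_2^2=\sum_v\tr\big(G_v^*[A'',B_v]\big)+\sum_v\tr\big(G_v^*[A',B_v'']\big)+\sum_v\tr\big(G_v^*[A',B_v']\big),$$
and we bound the absolute values of the three sums in turn, each time by Cauchy--Schwarz.

Lemma \ref{gradient} gives $\sum_v\|[A'',B_v]\|_2^2\leq\|A''\|_2^2/(2t)$. So the first sum is at most $I/\sqrt{2tD}$.

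For the second sum, note that $\tr(G_v^*[A',B_v''])=-\tr([G_v,A']B_v'')$ and
$$[G_v,A']=\tfrac14\big(AB_vA'-B_vAA'-A'AB_v+A'B_vA\big).$$
As $A$ is unitary, Lemma \ref{gradient} applies to each of the four terms, and the triangle inequality gives $\sum_v\|[G_v,A']\|_2^2\leq\|A'\|_2^2/(2t)$. With \eqref{Bbounds}, the second sum is at most $Ie^{-td}/\sqrt{2t\beta}$.

For the third sum we use Proposition \ref{lie} with $\kappa=d/D$. If $|x|\leq D$ and $|y|\leq d$, then
$$(1+2\kappa)^{|x|}(1+2/\kappa)^{|y|}\leq e^{2d}(3D/d)^d.$$
Furthermore, $\sum_v|\hat B_v'(y)|^2\leq d\,|\hat A(y)|^2$ for all $y$, and by \eqref{fourier}
$$\sum_{x\sim y}|\hat A(x)|^2|\hat A(y)|^2\leq\sum_{(v,w):\ v\sim w}I_vI_w\leq M(A)=\delta I.$$
Hence $\sum_v\|[A',B_v']\|_2^2\leq4d\delta I(3e^2D/d)^d$. So the third sum is at most $2I\sqrt{d\delta}\,(3e^2D/d)^{d/2}$.
\end{proof}

\section{The Jordan product}\label{sect:jordan}

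We keep the notation of Section \ref{sect:lie}. The first identity below is a form of the well-known anticommutation relation for a pair of projections; see \cite{ASS}. It takes the place of the fact that a classical derivative has values in $\{0,\pm1\}$.

\begin{lemma}\label{jordan}
For $v\in\cV$ we have $A\circ A_v=A_v^2$. Consequently, for all $Y\in\fC$,
$$\tr(A_vY)=\tr(AA_v^2Y)+\tr\big(A_vA\,[A,Y]\big).$$
\end{lemma}

\begin{proof}
Since $A$ and $\tau_v(A)$ both square to $\one$, the elements $A\circ A_v$ and $A_v^2$ both equal $\frac12(\one-A\circ\tau_v(A))$.

Now $A_vY=A_vA\,(A\circ Y)+A_vA\,[A,Y]$, and
$$\tr\big(A_vA\,(A\circ Y)\big)=\tfrac12\tr\big((A_v+AA_vA)Y\big)=\tr\big(A(A\circ A_v)Y\big)=\tr(AA_v^2Y).\qedhere$$
\end{proof}

We use this to bound the function
$$F(t)=\sum_v\tr(A_vB_v)=\sum_x|x|\,e^{-t|x|}\,|\hat A(x)|^2,$$
which measures the part of the total influence coming from degrees up to about $1/t$.

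\begin{proposition}\label{estimate}
For all $t>0$ and $D\geq d>0$ we have
$$\frac{F(t)}{I}\ \leq\ 3^{d/2}\delta^{1/4}+e^{-td}+\left(\frac1{\sqrt{2tD}}+\frac{e^{-td}}{\sqrt{2t\beta}}+2\sqrt{d\delta}\,\Big(\frac{3e^2D}{d}\Big)^{d/2}\right)^{1/2}.$$
\end{proposition}

\begin{proof}
Lemma \ref{jordan} with $Y=B_v$ gives
$$F(t)\leq\sum_v|\tr(AA_v^2B_v')|+\sum_v|\tr(AA_v^2B_v'')|+\sum_v\|A_v\|_2\,\|[A,B_v]\|_2.$$

As $\|A_v\|_\infty\leq1$, we have $\|A_v^2\|_{4/3}\leq I_v^{3/4}$. By H\"older's inequality, Lemma \ref{bonami} and \eqref{Bbounds},
$$|\tr(AA_v^2B_v')|\leq\|A_v^2\|_{4/3}\|B_v'\|_4\leq3^{d/2}I_v^{5/4}.$$
Moreover $\sum_vI_v^{5/4}\leq I^{3/4}(\sum_vI_v^2)^{1/4}\leq I\delta^{1/4}$. This gives the first term of the claimed bound.

The second term comes from $|\tr(AA_v^2B_v'')|\leq\|A_v\|_2\|B_v''\|_2\leq e^{-td}I_v$. The third comes from Cauchy--Schwarz and Lemma \ref{commute}.
\end{proof}

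\section{Influences of Boolean elements}\label{sect:influences}

As in the semigroup approach to influences \cite{CEL,RWZ}, we start from the identity $\Var(A)=\int_0^\infty F(t)\,dt$, which follows from \eqref{fourier}. We use it to select a time $t$ at which $F$ is large, and then choose $d$ and $D$ to suit this $t$.

\begin{proof}[Proof of Theorem \ref{main}]
We have to show that $\log(1/\delta)\leq256\beta$.

Put $t_0=1/(2\beta)$. There is a $t\geq t_0$ with $F(t)\geq I/(2\beta t)^2$. For otherwise, as $F\leq I$ everywhere,
$$\Var(A)<t_0I+\int_{t_0}^\infty\frac{I}{(2\beta t)^2}\,dt=\frac I\beta=\Var(A).$$
Fix such a $t$ and define
$$K=2\beta t\geq1,\qquad\varepsilon=\frac1{8K^2},\qquad\ell=\log\frac1\varepsilon>2,\qquad d=\frac{2\ell}{t},\qquad D=\frac1{t\varepsilon^4}.$$
Then $F(t)/I\geq8\varepsilon$. Also $D/d=e^{4\ell}/(2\ell)\geq1$, and
$$e^{-td}=\varepsilon^2,\qquad\frac1{\sqrt{2tD}}\leq\varepsilon^2,\qquad\frac1{\sqrt{2t\beta}}\leq1,\qquad\frac{3e^2D}{d}\leq\frac{3e^2}{4\varepsilon^4}\leq\varepsilon^{-5}.$$
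So Proposition \ref{estimate} yields
$$8\varepsilon\leq3^{d/2}\delta^{1/4}+\varepsilon^2+\sqrt2\,\varepsilon+\sqrt2\,(d\delta)^{1/4}\varepsilon^{-5d/4}\leq2\varepsilon+3\delta^{1/4}\varepsilon^{-2d}.$$
In the last step we used $\varepsilon\leq1/8$, $3^{d/2}\leq\varepsilon^{-2d}$ and $d^{1/4}\leq e^{d/4}\leq\varepsilon^{-3d/4}$. It follows that $\delta^{1/4}\geq\varepsilon^{2d+1}$. Since $d=4\beta\ell/K$, we obtain
\begin{equation}\label{almost}
\log\frac1\delta\leq8d\ell+4\ell=32\beta\,\frac{\ell^2}{K}+4\ell.
\end{equation}

It remains to bound these two terms. First,
$$\frac{\ell^2}{K}=\sqrt8\,\ell^2e^{-\ell/2}\leq16\sqrt8\,e^{-2}<7.$$
Second, $I/K^2\leq F(t)\leq e^{-t}I$ shows that $t\leq2\log K\leq2\sqrt K$. So $K=2\beta t\leq4\beta\sqrt K$, that is, $K\leq16\beta^2$. Therefore
$$\ell\leq\log2048+4\log\beta\leq8+4(\beta-1)\leq8\beta.$$
Now \eqref{almost} gives $\log(1/\delta)\leq224\beta+32\beta=256\beta$.
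\end{proof}

\begin{proof}[Proof of Theorem \ref{edges}]
We may assume $A\neq\pm\one$. Let $\mu=\max_vI_v(A)$ and $R=\mu|\cV|/\Var(A)$. Then $R\geq I(A)/\Var(A)\geq1$ and
$$M(A)\leq\mu^2(|\cV|+2|\cE|)=R^2\Var(A)^2/m.$$
As $I(A)\geq\Var(A)$ and $\Var(A)\leq1$, we find $I(A)/M(A)\geq m/R^2$. By Theorem \ref{main},
$$256R\geq\log m-2\log R\geq\log m-2R+2,$$
which is the lower bound. The second statement is Example \ref{ex:tribes}.
\end{proof}

\begin{example}[Unions of complete graphs]\label{ex:tribes}
Let $\Gamma$ be the disjoint union of complete graphs $C_1,\dots,C_m$ on $k$ vertices each. Then $|\cV|^2/(|\cV|+2|\cE|)=m$. The elements $u_i=k^{-1/2}\sum_{v\in C_i}v$ are Boolean and commute with each other. So for a function $h=\sum_S\hat h(S)\xi^S$ from $\{\pm1\}^m$ to $\{\pm1\}$, the element
$$A=\sum_S\hat h(S)\prod_{i\in S}u_i$$
is Boolean. If $x$ consists of one vertex from each $C_i$ with $i\in S$, then $|\hat A(x)|^2=\hat h(S)^2k^{-|S|}$, and all other coefficients vanish. Hence $\Var(A)=\Var(h)$, and $I_v(A)=I_i(h)/k$ for $v\in C_i$.

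For $m=1$ take $h=\xi_1$. For $m\geq2$ take the tribes function of Ben-Or and Linial \cite{BL}. That is, let $w$ be maximal with $w2^w\leq m$, choose $2^w$ disjoint blocks of $w$ variables, and put $h=-1$ exactly when all variables of some block equal $-1$. Then $h=1$ with probability $(1-2^{-w})^{2^w}\in[1/4,1/e]$, so $\Var(h)\geq3/4$. Moreover,
$$I_i(h)\leq2^{1-w}<\frac{4(w+1)}{m}\leq\frac{6(2+\log m)}{m}.$$
So all influences of $A$ are at most $6(2+\log m)/|\cV|$.
\end{example}

\section{Tensor products of matrix algebras}\label{sect:matrix}

Let $\Gamma$ be a perfect matching with $n$ edges. Map the two ends of the $j$-th edge to the Pauli matrices $X_j$ and $Z_j$ of the $j$-th qubit. This sends the basis $(\gamma_x)$ to the $4^n$ tensor products of Pauli matrices, up to phases. So it is an isomorphism from $\fC(\Gamma)$ to $M(2,\mathbb{C})^{\otimes n}$ preserving adjoints and traces.

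\begin{proof}[Proof of Theorem \ref{qkkl}(i)]
The map $E_j$ kills $\gamma_x$ if $x$ meets the $j$-th edge, and fixes it otherwise. So $\Inf_j(A)\geq I_v(A)$ for both ends $v$ of this edge. Now apply Theorem \ref{edges} with $|\cV|=2n$ and $m=n$.
\end{proof}

For a perfect matching we also have $M(A)\leq2I(A)\max_vI_v(A)$. So Theorem \ref{main} gives
\begin{equation}\label{matching}
I(A)\geq\frac1{256}\Var(A)\log\frac1{2\max_vI_v(A)}.
\end{equation}
This inequality does not involve the number of qubits. We may therefore use as many qubits as we like to simulate a site of dimension $q$.

\begin{proof}[Proof of Theorem \ref{qkkl}(ii)]
Assume $A\neq\pm\one$, and put $\mu=\max_j\Inf_j(A)$ and $r=\lceil\log_2q\rceil$. A \emph{register} is a group of $r$ qubits. Write its state space as $\mathbb{C}^q\oplus\mathbb{C}^{2^r-q}$. Let $p$ be the projection onto the second summand, so that $\theta=\tr(p)<1/2$. For $L\geq1$ we map $M(q,\mathbb{C})$ to the algebra of $L$ registers by
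$$\phi(W)=\sum_{k=1}^Lp^{\otimes(k-1)}\otimes(W\oplus0)\otimes\one^{\otimes(L-k)}.$$
The summands have pairwise orthogonal supports. So $\phi$ preserves products and adjoints, and
$$\phi(\one)=\one-p^{\otimes L},\qquad\tr\phi(W)=(1-\theta^L)\tr(W).$$
In particular $\|\phi(W)\|_2\leq\|W\|_2$. Put $\Phi=\phi^{\otimes n}$ and
$$\tilde A=\Phi(A)+\one-\Phi(\one).$$
This is a Boolean element on $nLr$ qubits, and $\Var(\tilde A)\to\Var(A)$ as $L\to\infty$.

Let $v$ be one of the $2r$ generators in register $k$ of site $j$. The projection $\partial_v$ kills the first $k-1$ summands of $\phi(W)$, so
$$\|\partial_v\phi(W)\|_2^2\leq\theta^{k-1}\|W\|_2^2\leq2^{1-k}\|W\|_2^2.$$
Norms of linear maps between Hilbert spaces are multiplicative under tensor products. Hence
$$\|\partial_v\Phi(A-E_jA)\|_2^2\leq2^{1-k}\Inf_j(A).$$
Each of $\Phi(E_jA)$ and $\Phi(\one)$ is the tensor product of $\one-p^{\otimes L}$, at site $j$, with an element of $2$-norm at most $1$. So their derivatives at $v$ have $2$-norm at most $2^{-L/2}$. Altogether
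$$I_v(\tilde A)\leq4\cdot2^{-k}\Inf_j(A)+8\cdot2^{-L}.$$
Therefore $I(\tilde A)\leq8rn\mu+16rnL2^{-L}$ and $\max_vI_v(\tilde A)\leq2\mu+8\cdot2^{-L}$. Apply \eqref{matching} to $\tilde A$ and let $L\to\infty$. We get
$$8rn\mu\geq\frac1{256}\Var(A)\log\frac1{4\mu}.$$
If $4\mu\leq n^{-1/2}$, this gives the claim. Otherwise $\mu>1/(4\sqrt n)\geq(\log n)/(4n)$, and the claim holds as well.
\end{proof}

\begin{remark}
The factor $\log q$ cannot be avoided, even for diagonal matrices. Take $n=q$ and the function on $\{1,\dots,q\}^n$ that is $-1$ if some coordinate equals $1$, and $+1$ otherwise. Its variance is at least $3/4$ and its influences are at most $4/n$.
\end{remark}

\section{The theorems of Talagrand and Friedgut}\label{sect:examples}

We close with the two examples that prove Theorem \ref{negative}. Both use $N$ \emph{control} qubits and some \emph{target} qubits. For $\xi\in\{\pm1\}^N$ let $\Pi_\xi$ be the projection onto the joint eigenvector on which the matrix $Z$ of the $i$-th control has eigenvalue $\xi_i$. Put $s(\xi)=N^{-1/2}\sum_i\xi_i$.

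Suppose that $P(s)$, for $s\in\mathbb{R}$, is a Boolean element of trace $0$ on the targets, and that $\|P(s)-P(s')\|_2\leq\Lambda|s-s'|$. Then
$$A=\sum_\xi\Pi_\xi\otimes P(s(\xi))$$
is Boolean with variance $1$. For a control $i$, the map $E_i$ averages over $\xi_i$, and changing $\xi_i$ moves $s(\xi)$ by $2/\sqrt N$. So
\begin{equation}\label{control}
\Inf_i(A)\leq\Lambda^2/N.
\end{equation}
For a target $j$, the influence $\Inf_j(A)$ is the average over $\xi$ of $\Inf_j(P(s(\xi)))$.

\begin{example}[One rotating qubit]\label{ex:junta}
Take one target and $P(s)=\cos(s)Z+\sin(s)X$, so that $\Lambda=1$. By \eqref{control} the influences sum to at most $2$.

Let $J$ be a set of $k\leq N/2$ controls. The orthogonal projection onto the operators acting on $J$ and the target averages over the remaining $\xi_i$. This multiplies $\exp(\sqrt{-1}\,s(\xi))$, with those variables removed, by $\cos(N^{-1/2})^{N-k}$. So the image of $A$ has squared norm
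$$\cos(N^{-1/2})^{2(N-k)}\leq e^{-(N-k)/N}\leq e^{-1/2}.$$
Hence $\|A-B\|_2^2\geq1-e^{-1/2}>1/3$ for every $B$ acting on at most $N/2$ qubits. This proves Theorem \ref{negative}(ii).
\end{example}

\begin{example}[A cycle]
Take $m\geq4$ targets, indexed by $\mathbb{Z}/m\mathbb{Z}$. For $j\in\mathbb{Z}$ put
$$P_{2j}=Z_j,\qquad P_{2j+1}=X_jX_{j+1}.$$
These elements satisfy the relations of the cycle graph of length $2m$. In particular, consecutive ones anticommute. If $ms=k+u$ with $k\in\mathbb{Z}$ and $0\leq u\leq1$, let
$$P(s)=\cos(\pi u/2)P_k+\sin(\pi u/2)P_{k+1}.$$
This is Boolean of trace $0$, and we may take $\Lambda=\pi m/2$. By \eqref{control}, each control has influence at most $3m^2/N$.

The element $P(s)$ acts trivially on target $j$ unless $s$ lies, modulo $2$, in a fixed interval of length $4/m$. As $N\to\infty$, the distribution of $s(\xi)$ tends to the standard normal distribution. Its density $\varphi$ is unimodal, so
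$$\sum_{k\in\mathbb{Z}}\varphi(y+2k)\leq\varphi(0)+\tfrac12<1$$
for all $y$. Hence, for $N$ large enough in terms of $m$, each target has influence at most $4/m$.

The function $u\mapsto u/\log(e/u)$, with value $0$ at $0$, is increasing on $[0,1]$. So for such $N$,
$$\sum_j\frac{\Inf_j(A)}{\log(e/\Inf_j(A))}\leq\frac{4}{\log(em/4)}+\frac{3m^2}{\log(eN/(3m^2))},$$
where the sum is over all qubits. Choosing first $m$ and then $N$ large makes this smaller than any given $\varepsilon>0$. This proves Theorem \ref{negative}(i).
\end{example}

\end{document}
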